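\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}[theorem]

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\renewcommand{\Re}{{\mathfrak{Re}}}
\renewcommand{\O}{{\mathcal{O}}}
\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\renewcommand{\i}{{\mathrm{i}}}
\renewcommand{\d}{{\mathrm{d}}}
\newcommand{\mn}{\mathbf{n}}
\newcommand{\ma}{\mathbf{a}}
\newcommand{\half}{\tfrac{1}{2}}

\numberwithin{equation}{section}

\begin{document}
\title[Discrete moments of cusp form $L$-functions]{Pairs of horocycles and discrete moments of cusp form $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic mean square of the $L$-function of a holomorphic or Maass cusp form of level one along every arithmetic progression on the critical line. It follows from a formula for the second moment twisted by $x^{\i t}$, whose error term saves a power of the height uniformly over all real $x>0$. The results are unconditional.
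\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a holomorphic or Maass cusp form for $\SL_2(\Z)$ which is an eigenfunction of the Hecke operators. Write $\la(n)$ for its normalized eigenvalues, which are real, and put $L(s)=\sum\la(n)n^{-s}$, so that the critical line is $\Re(s)=\half$. Define $c_f>0$ and $c_f'$ by
\begin{equation*}
D(s):=\sum_{n=1}^\infty\frac{\la(n)^2}{n^{s}}=\frac{\zeta(s)L(s,\mathrm{sym}^2f)}{\zeta(2s)}=\frac{c_f}{s-1}+c_f'+\O(|s-1|).
\end{equation*}
The continuous mean square is classical (see Good~\cite{Good2} for holomorphic $f$):
\begin{equation}\label{eq:cont}
\frac1T\int_0^T\left|L(\half+\i t)\right|^2\d t=2c_f\log\frac{T}{2\pi e}+2c_f'+o(1).
\end{equation}

A harder problem is to find the mean square when $t$ runs through an arithmetic progression $\a n+\b$. Such means were studied to the right of the critical line by Good~\cite{Good1} in 1978. On the line itself there are of order $\log T$ zeros between neighbouring sample points, and the sum need not resemble the integral. For the Riemann zeta function the problem was solved in~\cite{LR}.

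\begin{theorem}\label{thm:LR}
{\bf (Li and Radziwi\l\l).}
Fix $\a>0$, $\b\in\R$ and a smooth $w\geq0$ supported in $[1,2]$. As $N\to\infty$,
\begin{equation*}
\sum_n\left|\zeta(\half+\i(\a n+\b))\right|^2w\Big(\frac nN\Big)\sim(1+\eta(\a,\b))\int\left|\zeta(\half+\i(\a t+\b))\right|^2w\Big(\frac tN\Big)\d t ,
\end{equation*}
where $\eta(\a,\b)$ is explicit, and is zero if $e^{2\pi\ell/\a}$ is irrational for every integer $\ell\geq1$.
\end{theorem}

To our knowledge the corresponding problem for cusp forms has remained open. Poisson summation turns the discrete mean into about $\log T$ twisted moments
\begin{equation}\label{eq:twist}
\int_T^{2T}\left|L(\half+\i t)\right|^2x^{\i t}\,\d t,\qquad x=e^{2\pi\ell/\a},
\end{equation}
with $x$ as large as $T^2$. When $x=a/b$ and $ab$ is below a small power of $T$, smoothed integrals of this kind are evaluated through shifted convolution sums, as in the work of Hafner~\cite{Haf1,Haf2} and of Andersen and Thorner~\cite{AT}. For general $x$ one meets instead a sum of $\la(m)\la(n)$ over the lattice points in a thin sector about the line $m=xn$. Even for bounded coefficients, taking absolute values gives a term of size $T$ for each $\ell$, and together these are as large as the main term.

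In section~\ref{sect:twist} we evaluate \eqref{eq:twist} with an error $\O(T^{1-\delta})$ for every real $x>0$, with no condition on the size or the arithmetic nature of $x$. In section~\ref{sect:discrete} we deduce that for all $\a>0$ and $\b\in\R$,
\begin{equation*}
\frac1N\sum_{n\leq N}\left|L(\half+\i(\a n+\b))\right|^2=2c_f\big(1+\eta_f(\a,\b)+o(1)\big)\log N ,
\end{equation*}
with $\eta_f$ given in corollary~\ref{cor:all}. We also obtain the constant term for algebraic $\a$, a power saving for almost all $\a$, and a formula in which the step $\a$ may grow like a small power of the height. The Ramanujan conjecture is not assumed.

The proof writes \eqref{eq:twist} as an integral over two horocycles which move at different speeds. The period formula that we start from is of the type used by Michel and Venkatesh~\cite{MV}. Pairs of horocycles of this kind, and their link with correlations of Hecke eigenvalues, were studied by Blomer and Michel~\cite{BM}. Our power saving comes from the effective equidistribution theorem of Lindenstrauss, Mohammadi and Wang~\cite{LMW}, and we rule out its exceptional cases by the linearization method of Dani and Margulis~\cite{DM}.

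Implied constants may depend on $f$, the height $T$ is always large, and $e(u)=e^{2\pi\i u}$.

\section{The twisted moment calculation}\label{sect:twist}

We use the bound $\la(n)\ll n^{7/64+\eps}$ of Kim and Sarnak~\cite{KS} and the Rankin--Selberg bound $\sum_{n\leq K}\la(n)^2\ll K$. Writing $k=k_1k_2$ with $k_1\mid a^\infty$ and $(k_2,a)=1$, these give $\sum_{k\leq K}\la(ak)^2/k\ll a^{1/4}\log 2K$. Hence
\begin{equation}\label{eq:abs}
\sum_{k\leq K}\frac{|\la(ak)\la(bk)|}{k\sqrt{ab}}\ll(ab)^{-3/8}\log 2K .
\end{equation}
For coprime $a,b$ the Hecke relations give
\begin{equation*}
\sum_{k=1}^\infty\frac{\la(ak)\la(bk)}{k^s}=\varrho_s(ab)D(s),\qquad
\varrho_s(p^j)=\frac{\la(p^j)-\la(p^{j-2})p^{-s}}{1+p^{-s}}\quad(j\geq1),
\end{equation*}
where $\varrho_s$ is multiplicative and $\la(p^{-1})=0$. Thus $\varrho_s(r)\ll r^{1/8}$ for $\Re(s)\geq\frac34$. Put
\begin{equation*}
M_r(t):=2\Res_{s=0}\ \frac1s\Big(\frac{t}{2\pi}\Big)^s\frac{\varrho_{1+s}(r)D(1+s)}{r^{(1+s)/2}} .
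\end{equation*}
This is linear in $\log t$, with both coefficients $\O(r^{-1/3})$, and the coefficient of $\log t$ is $2c_f\varrho_1(r)/\sqrt r$.

Set $Q=T^{1/200}$. We call $x>0$ \emph{major} if there are coprime positive integers $a,b$ with
\begin{equation*}
ab\leq Q,\qquad|\log(xb/a)|\leq Q/T ,
\end{equation*}
and \emph{minor} otherwise. There is at most one such pair. Define $m_x(t)=(xb/a)^{\i t}M_{ab}(t)$ if $x$ is major, and $m_x(t)=0$ if $x$ is minor. For $t\asymp T$ we have
\begin{equation}\label{eq:m bound}
m_x(t)\ll\min(x,1/x)^{1/3}\log T .
\end{equation}

\begin{theorem}\label{thm:twist}
There is an absolute constant $\delta>0$ such that, uniformly for $x>0$,
\begin{equation*}
\int_T^{2T}\left|L(\half+\i t)\right|^2x^{\i t}\,\d t=\int_T^{2T}m_x(t)\,\d t+\O\left(T^{1-\delta}\right).
\end{equation*}
\end{theorem}

\noindent\textbf{Proof.}
Let $G=\SL_2(\R)$, $\Gamma=\SL_2(\Z)$ and
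\begin{equation*}
\mn(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad\ma(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\end{equation*}
Fix a real smooth function $V$ which is supported in $[\half,4]$ and equals $1$ on $[\frac23,3]$. The Kirillov model of the representation generated by $f$ contains every smooth compactly supported function on $(0,\infty)$ (see~\cite{BH}). So there is a smooth function $\phi$ on $\Gamma\backslash G$, of mean zero and rapidly decreasing in the cusp together with all its derivatives, such that
\begin{equation*}
\phi(\mn(u)\ma(y))=\sum_{m=1}^\infty\frac{\la(m)}{\sqrt m}V(2\pi my)e(mu).
\end{equation*}

\smallskip\noindent\emph{Step 1: a period formula.}
For $u>0$ let $P(u)=\phi(\mn(u)\ma(u/T))$. This is bounded, and vanishes for $u\geq T$. From the identity
\begin{equation*}
\begin{pmatrix}0&-1\\1&0\end{pmatrix}\mn(u)\ma\Big(\frac uT\Big)=\mn\Big(-\frac1u\Big)\ma\Big(\frac1{uT}\Big)\begin{pmatrix}1&0\\1/T&1\end{pmatrix}
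\end{equation*}
we obtain, for every fixed $j\geq0$,
\begin{equation}\label{eq:sym}
P(1/u)=\overline{P(u)}+\O(1/T),\qquad P(u)\ll(uT)^j .
\end{equation}
Termwise integration against $u^s$ for large $\Re(s)$, followed by analytic continuation, gives
\begin{equation*}
\int_0^\infty P(u)u^{-\i t}\frac{\d u}{u}=L(\half-\i t)W(t),\qquad W(t):=\int_0^\infty V\Big(\frac{2\pi u}{T}\Big)e(u)u^{-\i t}\frac{\d u}{u}.
\end{equation*}
By stationary phase at $u=t/2\pi$,
\begin{equation}\label{eq:varpi}
\varpi(t):=\frac{t|W(t)|^2}{2\pi}=1+\O(1/T)\qquad\text{for }\tfrac34T\leq t\leq\tfrac52T .
\end{equation}
Parseval's formula now reads
\begin{equation*}
I(x):=\frac1{2\pi}\int_{\R}\left|L(\half+\i t)W(t)\right|^2x^{\i t}\,\d t=\int_0^\infty P(u\sqrt x)\,\overline{P(u/\sqrt x)}\,\frac{\d u}{u}.
\end{equation*}
We claim that there is an absolute $\delta_0$, with $0<\delta_0<1/200$, such that
\begin{equation}\label{eq:claim}
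I(x)=\int_0^\infty V(t/T)^2m_x(t)\frac{\d t}{t}+\O\left(T^{-\delta_0}\right).
\end{equation}

By conjugation we may take $x\geq1$. Fix a smooth $\psi$ which vanishes on $(0,\half]$ and satisfies $\psi(u)+\psi(1/u)=1$. We apply the first part of \eqref{eq:sym} for $T^{-2}\leq u\leq2$ and the second for $u<T^{-2}$. This gives
\begin{equation}\label{eq:fold}
I(x)=2\int_0^\infty\psi(u)P(u\sqrt x)\,\overline{P(u/\sqrt x)}\,\frac{\d u}{u}+\O\Big(\frac{\log T}{T}\Big).
\end{equation}
Write $\psi=\sum\omega_U$ over $U=1,2,4,\dots$, with $\omega_U$ supported in $[U/2,2U]$ and $\omega_U^{(j)}\ll U^{-j}$. Let $I_U$ be the integral in \eqref{eq:fold} with $\omega_U$ in place of $\psi$. Only $\O(\log T)$ of these are non-zero. Expanding both factors,
\begin{equation}\label{eq:expand}
I_U=\sum_{m,n}\frac{\la(m)\la(n)}{\sqrt{mn}}\int_0^\infty\omega_U(u)V\Big(\frac{2\pi nu\sqrt x}{T}\Big)V\Big(\frac{2\pi mu}{T\sqrt x}\Big)e\Big(\frac{(nx-m)u}{\sqrt x}\Big)\frac{\d u}{u}.
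\end{equation}
Here
\begin{equation*}
n\asymp N:=\frac{T}{U\sqrt x},\qquad m\asymp M:=\frac{T\sqrt x}{U}.
\end{equation*}
When $M\leq T^{6/5}$, repeated integration by parts allows us to discard, with an error $\O(1/T)$, any terms which do not satisfy
\begin{equation}\label{eq:near}
|nx-m|\leq Q^{1/2}M/T .
\end{equation}

\smallskip\noindent\emph{Step 2: minor $x$.}
There are four cases.

(a) Suppose $N>T^{1/10}$. Then $U\sqrt x$ and $U/\sqrt x$ both lie between $T^{-9/10}$ and $T^{9/10}$. Let $S=T^{1-c}$ be as in theorem~\ref{thm:horo} below, and cover $[U/2,2U]$ by $\O(T/S)$ consecutive intervals $[u_0,u_0(1+S/T)]$. On one of them put $u_1=u_0\sqrt x$, $u_2=u_0/\sqrt x$ and $u=u_0(1+s/T)$. Then
\begin{equation*}
P(u_i(1+s/T))=\phi\big(\mn(u_i)\ma(u_i/T)\mn(s)\ma(1+s/T)\big).
\end{equation*}
Removing the factor $\ma(1+s/T)$ changes this by $\O(S/T)$, and $\omega_U(u)\,\d u/u=(\omega_U(u_0)+\O(S/T))\,\d s/T$. So theorem~\ref{thm:horo} gives $I_U\ll T^{-c}+T^{-c'}$.

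(b) Suppose $N\leq T^{1/10}$ and $M>T^{6/5}$. By \eqref{eq:sym} we may replace $\overline{P(u/\sqrt x)}$ by $P(\sqrt x/u)$ before expanding. Now $m\asymp T^2/M<T^{4/5}$, and the phase $\sqrt x(nu+m/u)$ has second derivative $\asymp T/U^2$. Each integral is therefore $\O(T^{-1/2})$, and
\begin{equation*}
I_U\ll T^{-1/2}\left(NT^2/M\right)^{1/2}+T^{-1}\ll T^{-1/20}.
\end{equation*}

(c) Suppose $N\leq T^{1/10}$ and $T^{1/2}\leq M\leq T^{6/5}$. Using \eqref{eq:near} and $\la(m)\ll m^{1/8}$,
\begin{equation*}
I_U\ll N^{1/2}\left(1+Q^{1/2}M/T\right)M^{-3/8}+T^{-1}\ll T^{-1/8}.
\end{equation*}

(d) Suppose $N\leq T^{1/10}$ and $M<T^{1/2}$. Any two solutions of \eqref{eq:near} have $|mn'-m'n|\ll NQ^{1/2}M/T=o(1)$, so all solutions give the same reduced fraction $m/n=a/b$. It satisfies $\log(xb/a)\ll Q^{1/2}/T$, and therefore $ab>Q$ because $x$ is minor. By \eqref{eq:abs}, $I_U\ll Q^{-3/8}\log T$.

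Summing over $U$ proves \eqref{eq:claim} for minor $x$.

\smallskip\noindent\emph{Step 3: major $x$.}
Let $a/b$ be the fraction attached to $x$. Then $x\leq2Q$ and $M\ll Q^{1/2}T$. Put $h=an-bm$, so that
\begin{equation}\label{eq:h}
nx-m=h/b+n(x-a/b),\qquad n(x-a/b)\ll QM/T .
\end{equation}
Under \eqref{eq:near} we have $h\ll Q^2M/T\ll Q^{5/2}$. If also $h\neq0$, then $M\gg T/Q^2$ and so $U\ll Q^{5/2}$.

For these terms we use a theorem of Harcos~\cite[Theorem 1]{Har}, which holds for holomorphic and Maass forms. If $(a,b)=1$, $h\neq0$, and $F(\xi_1,\xi_2)$ is supported in $\xi_1,\xi_2\asymp X$ with $F^{(i,j)}\ll_{i,j}(Z/X)^{i+j}$, where $X,Z\geq1$, then
\begin{equation*}
\sum_{an-bm=h}\la(n)\la(m)F(an,bm)\ll Z^{11/10}X^{9/10+\eps}.
\end{equation*}
Fix $h$ and $u$ in \eqref{eq:expand}, substitute \eqref{eq:h} into the exponential, and take out the factor $(MN)^{-1/2}=U/T$. The theorem applies with $Z=Q$ and $X=bM\ll Q^{3/2}T$. So the terms with $h\neq0$ contribute to $I_U$ an amount
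\begin{equation*}
\ll Q^{5/2}\cdot Q^{5/2}T^{-1}\cdot Q^{11/10}\left(Q^{3/2}T\right)^{9/10+\eps}\ll T^{-1/20}.
\end{equation*}

We keep all the terms with $h=0$, which are $m=ak$, $n=bk$, and sum them over $U$. Put $r=ab$, $v=\log(xb/a)$ and $t=2\pi ku\sqrt r$. The last three factors in the integrand of \eqref{eq:expand} become
\begin{equation*}
V(te^{v/2}/T)\,V(te^{-v/2}/T)\,e^{2\i t\sinh(v/2)}=V(t/T)^2e^{\i tv}+\O(Q/T),
\end{equation*}
with $t\asymp T$. By \eqref{eq:abs} these terms contribute to \eqref{eq:fold}
\begin{equation*}
\int_0^\infty V(t/T)^2e^{\i tv}\left\{2\sum_{k=1}^\infty\frac{\la(ak)\la(bk)}{k\sqrt r}\,\psi\Big(\frac{t}{2\pi k\sqrt r}\Big)\right\}\frac{\d t}{t}+\O\Big(\frac{Q\log T}{T}\Big).
\end{equation*}
The entire function $\Psi(s)=\int\psi'(y)y^{-s}\d y$ is even, decays rapidly in vertical strips, and has $\Psi(0)=1$. By Mellin inversion the expression in braces is
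\begin{equation*}
\frac{2}{2\pi\i}\int_{(1)}\Big(\frac t{2\pi}\Big)^s\frac{\varrho_{1+s}(r)D(1+s)}{r^{(1+s)/2}}\Psi(s)\frac{\d s}{s}=M_r(t)+\O\left(T^{-1/4}\right),
\end{equation*}
on moving the contour to $\Re(s)=-\frac14$. This completes the proof of \eqref{eq:claim}.

\smallskip\noindent\emph{Step 4: changing the weight.}
Let
\begin{equation*}
E(t)=\frac{\left|L(\half+\i t)W(t)\right|^2}{2\pi}-\frac{V(t/T)^2}{t}\sum_{\substack{(a,b)=1\\ab\leq Q}}(b/a)^{\i t}M_{ab}(t).
\end{equation*}
We multiply by $x^{\i t}$ and integrate. A term with $|\log(xb/a)|>Q/T$ gives $\O_j((T|\log(xb/a)|)^{-j}\log T)$ for every $j$. Also $I(x)\ll(T^2/x)^3\leq1/x$ for $x\geq T^3$, by \eqref{eq:sym} and the support of $P$. Together with \eqref{eq:claim} this shows that, for all $x>0$,
\begin{equation*}
\int_\R E(t)x^{\i t}\,\d t\ll T^{-\delta_0}B(x),\qquad B(x):=\Big(1+\frac{|\log x|}{\log T}\Big)^{-2}.
\end{equation*}

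Put $\Delta=T^{-\delta_0/2}\geq Q^{-1/2}$, and let $w$ be smooth and supported in $[\frac34,\frac52]$, with $w^{(j)}\ll_j\Delta^{-j}$. Then $\tau w(\tau)=\int k(\xi)e^{\i\xi\tau}\d\xi$ with $k(\xi)\ll(1+\Delta|\xi|)^{-4}$. Apply the last estimate at $xe^{\xi/T}$ and integrate against $Tk(\xi)$, noting that $B(xe^{\xi/T})\leq(1+|\xi|/T)^2B(x)$. The terms with $|\log(xb/a)|>Q/T$ can again be removed by parts, since $\Delta Q\geq Q^{1/2}$. We obtain
\begin{equation}\label{eq:smooth}
\int\left|L(\half+\i t)\right|^2\varpi(t)w\Big(\frac tT\Big)x^{\i t}\,\d t=\int m_x(t)w\Big(\frac tT\Big)\d t+\O\left(\Delta TB(x)\right).
\end{equation}

Finally choose such functions $0\leq w_-\leq\mathbf 1_{(1,2]}\leq w_+$ which agree except within $\Delta$ of $1$ and $2$. By \eqref{eq:varpi}, and \eqref{eq:smooth} with $x=1$, the integrals of $|L(\half+\i t)|^2$ against $w_+(t/T)$ and $(w_+-w_-)(t/T)$ are $\O(T\log T)$ and $\O(\Delta T\log T)$ respectively. So we may replace $\varpi$ by $1$ and $w_+$ by $\mathbf 1_{(1,2]}$ in \eqref{eq:smooth}. The theorem follows with $\delta=\delta_0/3$.
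\qed

\medskip
It remains to prove the estimate used in case (a).

\begin{theorem}\label{thm:horo}
There are absolute constants $c,c'>0$ with the following property. Suppose $T^{-9/10}\ll u_1,u_2\ll T^{9/10}$ and that $x=u_1/u_2$ is minor. Put $g_i(s)=\mn(u_i)\ma(u_i/T)\mn(s)$ and $S=T^{1-c}$. Then
\begin{equation*}
\frac1S\int_0^S\phi(g_1(s))\,\overline{\phi(g_2(s))}\,\d s\ll T^{-c'}.
\end{equation*}
\end{theorem}

Let $\mathcal X=(\Gamma\backslash G)^2$, with the distance $d$ induced by a left-invariant Riemannian metric on $G^2$. Let $H$ be the diagonal copy of $G$, through which $\mn(s)$ and $\ma(y)$ act on $\mathcal X$. We need the following case of~\cite[Theorem 1.2]{LMW}. It is written here for right actions, and we use the last two alternatives only at one end of the orbit.

\begin{theorem}\label{thm:LMW}
{\bf (Lindenstrauss, Mohammadi and Wang).}
There are constants $A\geq1$, $\kappa>0$ and a Sobolev norm $\mathcal S$ such that for every $p\in\mathcal X$, every $R$ exceeding an absolute constant, and every $S\geq R^A$, at least one of the following holds.
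\begin{enumerate}
\item For all $\varphi\in C_c^\infty(\mathcal X)$, the mean of $\varphi(p\,\mn(s))$ over $[0,S]$ differs from the mean of $\varphi$ over $\mathcal X$ by at most $\mathcal S(\varphi)R^{-\kappa}$.
\item There are a periodic orbit $qH$ of volume at most $R^A$ and an element $g\in G^2$ with $\|g\|\leq R^A$ such that $d(p\,\mn(s),qHg)\leq R^A(s/S)^{1/A}$ for $0\leq s\leq S$.
\item The injectivity radius at $p\,\ma(S)$ is at most $R^A/S$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof of theorem~\ref{thm:horo}.}
Take $p=\Gamma^2(g_1(0),g_2(0))$ and
\begin{equation*}
R=Q^{1/(16A^2)},\qquad S=T/R,\qquad S'=SR^{-5A^2},
\end{equation*}
so that $T/S'\leq R^{6A^2}$. The function $\phi\otimes\overline\phi$ has mean zero, and by rapid decay it is a limit in the norm $\mathcal S$ of compactly supported functions. So alternative (1) gives the theorem, and we must exclude the other two.

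For $g\in G$ let $\hgt(g)$ be the maximum of $|vg|^{-2}$ over primitive row vectors $v\in\Z^2$. The injectivity radius of $\Gamma\backslash G$ at $g$ is $\asymp1/\hgt(g)$, and $\hgt(\mn(u)\ma(y))\leq\max(y,1/y)$. Hence
\begin{equation}\label{eq:height}
\hgt(g_i(0)\ma(y))\ll T^{9/10}\cdot T/y\qquad(1\leq y\leq T).
\end{equation}
Taking $y=S$ excludes (3), because $R^{A+2}=o(T^{1/10})$.

Assume (2). We shall twice use the Remez inequality: if $\Pi\geq0$ is a polynomial of degree at most $k$ with supremum $\mu>0$ on an interval $J$, then
\begin{equation}\label{eq:remez}
|\{s\in J:\Pi(s)\leq\eps\mu\}|\ll_k\eps^{1/k}|J| .
\end{equation}

Call $s\in[0,S']$ \emph{good} if $\hgt(g_1(s))$ and $\hgt(g_2(s))$ are both at most $Y$. We first show that the good points have measure at least $S'/2$ for a suitable absolute constant $Y$. For fixed $i$, the sets $J_v=\{s\in[0,S']:|vg_i(s)|<1\}$ are intervals. They are disjoint for different primitive $\pm v$, since $\det g_i(s)=1$. If $J_v=[0,S']$, then the two coordinates of $vg_i(0)$ are at most $2/S'$ and $1$ in modulus. This gives $\hgt(g_i(0)\ma(S'))\geq S'/5$, contrary to \eqref{eq:height}. So the quadratic $|vg_i(s)|^2$ has supremum $1$ on every non-empty $J_v$. By \eqref{eq:remez} the points which are not good have measure $\O(Y^{-1/2}S')$, as required.

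An orbit $\Gamma^2(h_1,h_2)H$ is periodic exactly when $h_1h_2^{-1}$ commensurates $\Gamma$. In that case $\sqrt\nu\,h_1h_2^{-1}$ is a primitive integer matrix for some integer $\nu\geq1$, and the volume of the orbit is $\asymp[\Gamma:\Gamma_0(\nu)]\geq\nu$. So $\nu\ll R^A$. For an integer matrix $\g$ of determinant $\nu$ define
\begin{equation*}
\Phi_\g(s)=g_1(s)^{-1}\g\,g_2(s),
\end{equation*}
whose entries are polynomials in $s$ of degree at most $2$. Write $g=(g',g'')$ and $K=\sqrt\nu\,g'^{-1}g''$, so that $\|K\|\ll R^{3A}$ in the Euclidean norm. For each $s\in[0,S']$, alternative (2) provides $\g_1,\g_2\in\Gamma$, $h\in G$ and $e_1,e_2=I+\O(R^{-4A})$ with
\begin{equation*}
g_1(s)=\g_1h_1hg'e_1,\qquad g_2(s)=\g_2h_2hg''e_2 .
\end{equation*}
For $\g=\sqrt\nu\,\g_1h_1h_2^{-1}\g_2^{-1}$ we have $\Phi_\g(s)=e_1^{-1}Ke_2$. So, with $\eps=R^{-1/2}$,
\begin{equation}\label{eq:cover}
\text{for each $s\in[0,S']$ there is a $\g$ with }\|\Phi_\g(s)-K\|^2\leq\eps^2 .
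\end{equation}

Let $B_\g=\{s\in[0,S']:\|\Phi_\g(s)-K\|^2\leq\eps\}$. At a good point both $g_i(s)$ lie in a fixed compact set modulo $\Gamma$, so $\|\Phi_\g(s)-\Phi_{\g'}(s)\|\gg1$ for $\g\neq\g'$. A good point therefore lies in only one $B_\g$. Consider all those connected components $J$ of the sets $B_\g$ which contain a good point. Each has a point that lies in no other. Among three intervals with a common point, one is always covered by the other two, so no point lies in three of them. Thus $\sum|J|\leq2S'$.

If none of these components were all of $[0,S']$, then $\|\Phi_\g-K\|^2$ would have supremum $\eps$ on each. By \eqref{eq:remez} and \eqref{eq:cover} the good points would then have measure $\O(\eps^{1/4}S')$, which is false. Hence there is a single $\g=(\g_{jk})$ with $\|\Phi_\g(s)\|\ll R^{3A}$ throughout $[0,S']$.

Put $\tau=1+s/T$ and $u_0=\sqrt{u_1u_2}$. Since $g_i(s)=\mn(u_i\tau)\ma(u_i/T)$, the upper right entry of $\Phi_\g(s)$ is
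\begin{equation*}
T\left(\frac{\g_{12}}{u_0}+\Big(\frac{\g_{11}}{\sqrt x}-\g_{22}\sqrt x\Big)\tau-\g_{21}u_0\tau^2\right).
\end{equation*}
This is $\O(R^{3A})$ for $1\leq\tau\leq1+S'/T$. So each of the three coefficients inside the bracket is
\begin{equation*}
\ll R^{3A}(T/S')^2/T\leq R^{15A^2}/T=o(Q/T).
\end{equation*}
As $u_0^{\pm1}\ll T^{9/10}$, the integers $\g_{12}$ and $\g_{21}$ vanish. Then $1\leq\g_{11}\g_{22}=\nu\leq Q$, and the middle coefficient gives $|\log(x\g_{22}/\g_{11})|\leq Q/T$. So $x$ is major, which is a contradiction.
\qed

\section{Discrete moments of the $L$-function}\label{sect:discrete}

For $\a>0$ and $\ell\in\Z$ write $x_\ell=e^{2\pi\ell/\a}$.

\begin{theorem}\label{thm:discrete}
With $\delta$ as in theorem~\ref{thm:twist}, and uniformly for $\a>0$ and $\b\in\R$,
\begin{multline*}
\a\sum_{T<\a n+\b\leq2T}\left|L(\half+\i(\a n+\b))\right|^2\\
=\sum_{\ell\in\Z}e\Big(-\frac{\ell\b}{\a}\Big)\int_T^{2T}m_{x_\ell}(t)\,\d t+\O\left((1+\a)T^{1-\delta}\right).
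\end{multline*}
\end{theorem}

\noindent\textbf{Proof.}
Let $F_\pm(t)=|L(\half+\i t)|^2\varpi(t)w_\pm(t/T)$, with $w_\pm$ as in step 4. Poisson summation and \eqref{eq:smooth} give
\begin{align*}
\a\sum_nF_\pm(\a n+\b)&=\sum_\ell e\Big(-\frac{\ell\b}{\a}\Big)\int F_\pm(t)x_\ell^{\i t}\,\d t\\
&=\sum_\ell e\Big(-\frac{\ell\b}{\a}\Big)\int m_{x_\ell}(t)w_\pm\Big(\frac tT\Big)\d t+\O\Big(\Delta T\sum_\ell B(x_\ell)\Big).
\end{align*}
We have $\sum_\ell B(x_\ell)\ll1+\a\log T$, and $\sum_\ell|m_{x_\ell}(t)|\ll(1+\a)\log T$ by \eqref{eq:m bound}. So replacing $w_\pm$ by $\mathbf 1_{(1,2]}$ in the last line leaves a total error $\O((1+\a)\Delta T\log T)$. By \eqref{eq:varpi}, the sum in the theorem lies between the sums of $F_-$ and $F_+$, up to factors $1+\O(1/T)$.
\qed

\begin{cor}\label{cor:all}
For fixed $\a>0$ and $\b\in\R$, as $N\to\infty$,
\begin{equation*}
\frac1N\sum_{n\leq N}\left|L(\half+\i(\a n+\b))\right|^2=2c_f\big(1+\eta_f(\a,\b)+o(1)\big)\log N .
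\end{equation*}
Here $\eta_f(\a,\b)=0$ if $x_\ell$ is irrational for all $\ell\geq1$. Otherwise, if the first rational term of $x_1,x_2,\dots$ is $a/b$ in lowest terms, then
\begin{equation}\label{eq:eta}
\eta_f(\a,\b)=2\sum_{j=1}^\infty\frac{\varrho_1\big((ab)^j\big)}{(ab)^{j/2}}\cos\Big(j\b\log\frac ab\Big).
\end{equation}
\end{cor}

\noindent\textbf{Proof.}
Divide theorem~\ref{thm:discrete} by $T\log T$. By \eqref{eq:m bound} the $\ell$th term is $\O(e^{-2\pi|\ell|/(3\a)})$, so we may let $T\to\infty$ term by term. If $x_\ell$ is irrational, then along those $T$ for which it is major the numerator and denominator of the attached fraction tend to infinity. The term therefore tends to zero. The rational $x_\ell$ form the group of powers $(a/b)^j$ with $j\in\Z$, or consist of $x_0=1$ alone. The term with $x_\ell=(a/b)^j$ tends to
\begin{equation*}
2c_f\,\varrho_1\big((ab)^{|j|}\big)(ab)^{-|j|/2}(a/b)^{-\i j\b}.
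\end{equation*}
Summing over $j$, and then over dyadic ranges, gives the result.
\qed

\begin{cor}\label{cor:generic}
For fixed algebraic $\a>0$ and fixed $\b$ there is a $C>0$ such that
\begin{equation*}
\frac1N\sum_{n\leq N}\left|L(\half+\i(\a n+\b))\right|^2=2c_f\log\frac{\a N}{2\pi e}+2c_f'+\O_{\a,\b}\left(N^{-C/\log\log N}\right).
\end{equation*}
For almost all $\a>0$ the same formula holds for every $\b$, with the error $\O_{\a,\b}(N^{-\delta})$.
\end{cor}

\noindent\textbf{Proof.}
The term $\ell=0$ in theorem~\ref{thm:discrete} has $m_1(t)=2c_f\log(t/2\pi)+2c_f'$. It gives the main term after summing over dyadic $T\geq\sqrt N$, and the lower heights contribute $\O(\sqrt N\log N)$ to the sum.

Suppose that $\ell\neq0$ and that $x_\ell$ is major, with fraction $a/b$. Put $r=16ab$. Then $\ell\ll\log r$, and
\begin{equation*}
\Lambda:=\frac{2\pi\ell}{\a}-\log\frac ab=-\frac{2\i\ell}{\a}\log(-1)-\log\frac ab
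\end{equation*}
satisfies $|\Lambda|\leq Q/T$. For algebraic $\a$ we have $\Lambda\neq0$ by the Gelfond--Schneider theorem, and Baker's bound~\cite[Theorem 1]{Baker} gives $\log(1/|\Lambda|)\ll_\a\log r\log\log r$. Thus $\log r\gg\log T/\log\log T$. There are $\O(\log T)$ such $\ell$, and each contributes $\O(r^{-1/3}T\log T)$. This proves the first statement.

By the Borel--Cantelli lemma, almost every $\a$ satisfies $|\Lambda|\gg_\a(ab)^{-2}$ for all $a,b\geq1$ and $\ell\neq0$. Since $Q^3=o(T)$, no $x_\ell$ with $\ell\neq0$ is then major for large $T$.
\qed

\subsection{Comparison with the zeta function}

The main term in corollary~\ref{cor:generic} is the continuous mean \eqref{eq:cont} at height $\a N$. In particular the values $L(\half+\i n)$ at the integers have the same mean square as the whole critical line, including the constant term.

The exceptional steps $\a$ are the same as in theorem~\ref{thm:LR}, but the correction now depends on $f$. For $\a=2\pi/\log p$ with $p$ prime, summing \eqref{eq:eta} gives
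\begin{equation*}
1+\eta_f(\a,\b)=\Big|\sum_{j=0}^\infty\frac{\la(p^j)}{p^{j(1/2+\i\b)}}\Big|^2\Big/\sum_{j=0}^\infty\frac{\la(p^j)^2}{p^j}.
\end{equation*}
This is what the Euler product suggests. The factor at $p$ is constant along the progression, so its squared modulus appears in place of its mean square.

\medskip
\noindent\textbf{Remark.}
The constant $\delta$ is determined by $A$ and $\kappa$ in theorem~\ref{thm:LMW}. It does not depend on $f$, but we have not computed it.

\end{document}
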